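\documentclass[12pt]{report}
\usepackage{amsmath,amssymb}
\title{Nahm transform \\ of $2g$-periodic instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\pfend}{\hfill$\Box$\par\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\hA}{\hat A}
\newcommand{\hE}{\hat E}
\newcommand{\vv}{\mathcal V}
\newcommand{\dd}{\mathcal D}
\newcommand{\del}{\overline\partial}
\newcommand{\Xo}{X^\circ}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}

\newtheorem{mthm}{Main Theorem}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\maketitle

\centerline{\bf ABSTRACT}
\medskip
We establish the Nahm correspondence for quaternionic instantons on
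$\R^{4g}$ which are periodic in $2g$ directions, for every $g\geq2$.
The torus of periods is assumed to be a simple abelian variety. The only
condition at infinity is that the energy grows at the slowest possible
rate.

In chapter 2 we show that this condition alone forces the curvature to
decay, the singular set to be finite, and the {\em spectral variety} to
be algebraic and Lagrangian.

In chapters 3 to 5 we prove that irreducible instantons with instanton
number $k>0$ correspond bijectively to irreducible singular {\em wild
harmonic bundles} of rank $k$ on the dual abelian variety. The divisor
along which these are singular is arbitrary, and so are the poles of the
Higgs field. Every other irreducible instanton is a summand of a tensor
product of two of the former.

\chapter{Overview and statement of the results}

The Nahm transform exchanges translation-invariant instantons with
solutions of a dual equation. For a lattice of rank two in $\R^4$ the
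picture is now complete.
\begin{itemize}
\item Jardim \cite{J} related $SU(2)$ instantons on $T^2\times\R^2$ to
solutions of Hitchin's equations with simple poles on the dual torus. He
assumed quadratic curvature decay and a holomorphic extension to
infinity, and asked how much of this follows from finite energy.
\item Biquard \& Jardim \cite{BJ} derived the extension from the decay.
\item Mochizuki \cite{M3} showed that the finite-energy instantons of all
ranks correspond to wild harmonic bundles on the dual torus.
\end{itemize}

Both sides make sense in every dimension. Harmonic bundles on an abelian
variety $A$ are the analytic counterpart of local systems and holonomic
$D$-modules. Their transforms should live on the hyperk\"ahler manifold
$T^{2g}\times\R^{2g}$ of flat line bundles on $A$, and Schnell
\cite[\S6]{Sc} has conjectured that holonomic $D$-modules can be
recognised there by a hyperk\"ahler condition. Several constructions of
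instantons point in this direction. Bartocci, Bruzzo \& Hern\'andez
Ruip\'erez \cite{BBH} transform quaternionic instantons between
hyperk\"ahler manifolds. Bonsdorff \cite{Bo} and Frejlich \& Jardim
\cite{FJ} transform smooth Higgs bundles on a curve. Madnick \& Windes
\cite{MW} transform complex Lagrangian graphs. These works do not
determine which instantons exist on $T^{2g}\times\R^{2g}$.

Our purpose is to prove the correspondence for $g\geq2$, starting from an
energy bound alone. Three features of the problem are absent in dimension
four. The instantons may be singular. The branch locus of the spectral
variety reaches infinity, so there is no single asymptotic model. Finally,
the harmonic bundles are singular along divisors which are themselves
arbitrarily singular.

\section{Instantons and harmonic bundles}

Let $A=\C^g/\Gamma$ be an abelian variety of dimension $g\geq2$ which is
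{\em simple}, i.e.\ has no proper non-zero abelian subvariety. A very
general polarised abelian variety has this property. We choose coordinates
$a$ in which the standard K\"ahler form $\omega$ is a polarisation. Put
$$ \hat\Gamma=\{z\in\C^g\ |\ {\rm Im}(z\cdot\bar\gamma)\in\pi\mathbb Z\
\ \forall\gamma\in\Gamma\},\qquad \hA=\C^g/\hat\Gamma,\qquad X=\hA\times V, $$
where $V=\C^g$ has coordinates $w$. All spaces carry their flat metrics,
$B_R(w)$ is a ball in $V$, and $A\times V=T^*A$.

\paragraph{Instantons.}
By a {\em form} on $X$ we mean a section of the exterior algebra on $2g$
constant generators $e_i,f_i$. A unitary connection on a bundle $E$
defines
$$ d_0=\sum e_i\nabla_{\bar z_i}+f_i\nabla_{\bar w_i},\qquad
d_1=\sum e_i\nabla_{w_i}-f_i\nabla_{z_i},\qquad
d_\lambda=d_0+\lambda d_1. $$
Thus $d_\lambda$ is the Dolbeault operator for the complex structure
$I_\lambda$ with coordinates $u=z+\lambda\bar w$, $v=w-\lambda\bar z$.
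The symbol $d_1$ always denotes the coefficient of $\lambda$.

The connection is an {\em instanton} if $d_\lambda^2=0$ for all $\lambda$.
Equivalently, its curvature has type $(1,1)$ and
\begin{equation}\label{eqs}
F_{w_i\bar z_j}=F_{w_j\bar z_i},\qquad F_{w_i\bar w_j}=-F_{z_j\bar z_i}.
\end{equation}
Such connections are also called hyperholomorphic. We allow a closed
singular set of locally finite $(4g-4)$-dimensional measure, and require
$F\in L^2_{\rm loc}$. The {\em degree} of $E$ is
$$ \deg E=\limsup_{R\to\infty}R^{2-2g}\int_{\hA\times B_R(0)}|F|^2. $$
For $g=1$ this would be the total energy. We shall see that it vanishes
only for flat connections.

\paragraph{Harmonic bundles.}
Let $(\vv,\theta)$ be a hermitian Higgs bundle on a dense Zariski open
subset of $A$. On ordinary differential forms put $d_0=\del+\theta$ and
$d_1=\partial+\theta^*$. The bundle is {\em harmonic} if $d_\lambda^2=0$
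for all $\lambda$. It is {\em wild} if moreover the characteristic
polynomial of $\theta$ has rational coefficients; this includes the tame
case. It is {\em singular} if it does not extend to a harmonic bundle on
all of $A$. We identify two bundles which are isomorphic on a smaller
Zariski open set.

On either side a {\em morphism} is a bundle map commuting with all
$d_\lambda$. Morphisms are parallel, and every object is an orthogonal
sum of irreducible ones.

\paragraph{The transform.}
The Poincar\'e bundle $P\to A\times X$ has connection form
$z\cdot d\bar a-\bar z\cdot da$ and Higgs field $w\cdot da$. Twisting by
$P$ therefore adds $u\cdot d\bar a+v\cdot da$ to $d_\lambda$. In another
gauge, the connection form is $a\cdot d\bar z-\bar a\cdot dz$.

The {\em Nahm transform} $\hE$ has as its fibre at $a$ the $L^2$ harmonic
$g$-forms with values in $E\otimes P_a$. Its connection and Higgs field
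are obtained by projecting $d$ and $w\cdot da$. (Singular points of $E$
are treated in section \ref{fred}.) The {\em instanton number} $k(E)$ is
the total rank of the singular irreducible summands of $\hE$.

\section{Statement of the main results}

\begin{mthm}\label{nahm}
For each $k>0$, the Nahm transform is a bijection between the isomorphism
classes of:
\begin{itemize}
\item irreducible instantons on $X$, of any rank, with finite degree and
instanton number $k$; and
\item irreducible singular wild harmonic bundles of rank $k$ on Zariski
open subsets of $A$.
\end{itemize}
\end{mthm}

The transform is well defined because of the next result. The
{\em spectral variety} $\Sigma\subset A\times V$ records the flat line
bundles from which $E$ is built on the general fibre $\hA\times\{w\}$; see
section \ref{spectral}.

\begin{mthm}\label{struct}
An instanton of finite degree has finitely many singular points, and
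$|F|=O(|w|^{-\gamma})$ for some $\gamma>0$. Its spectral variety is an
algebraic Lagrangian cycle in $T^*A$. If $\overline\Sigma$ is the closure
in $A\times\PP^g$ and $H$ is the hyperplane class, then
$$ \deg E=c_A\int_{\overline\Sigma}\omega\wedge H^{g-1}\ \in\ c_A\mathbb Z $$
for a constant $c_A>0$ independent of $E$.
\end{mthm}

\begin{cor}\label{all}
Every irreducible instanton of finite degree is a summand of
$E_1\otimes E_2$, where $E_1$ and $E_2$ correspond to wild harmonic
bundles under main theorem \ref{nahm}.
\end{cor}

The proof never resolves the singularities of a harmonic bundle. We add
to the Higgs field a term $t\,df$ with very strong poles, which makes the
inverse transform elementary, and then let $t\to0$. The main difficulty is
to show that every instanton with the given transform appears in this
limit. We find only a pointwise linear relation between the two. A
Liouville theorem, proved in the appendix, turns it into a parallel map.

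\chapter{Analytical background}

Throughout, $c$ and $C$ are positive constants, and commutators are graded.

\section{Hodge theory}

We recall Verbitsky's quaternionic K\"ahler identities \cite{V}. They are
local on $\mathbb H^n$. They apply also to harmonic bundles, which are the
translation-invariant case, and to products.

Let $\Omega$ be a 2-form which is locally $d_1d_0\varphi$ with $\varphi$
real. Assume that it is positive: at each point it equals
$\Omega_0=\sum e_i\wedge f_i$ after a quaternionic linear change of frame.
We declare such frames orthonormal and multiply Lebesgue measure by
$\Omega^n/\Omega_0^n$. Let $L=\Omega\wedge$ and $\Lambda=L^*$. With
coefficients in any instanton,
\begin{equation}\label{kahler}
d_0^*=-[\Lambda,d_1],\qquad d_1^*=[\Lambda,d_0].
\end{equation}
Hence $[d_1,d_0^*]=0$, and $\Delta=[d_0,d_0^*]=[d_1,d_1^*]$ commutes with
$L$ and $\Lambda$. Write $\dd=d_0+d_0^*$.

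Let $\beta$ be a compactly supported form of degree $q$. For any real
function $\varphi$, integration by parts gives
$$ |\langle[d_1d_0\varphi\wedge,\Lambda]\beta,\beta\rangle|
\leq C\,\big\||d_0\varphi|\beta\big\|\,\|\dd\beta\|. $$
This is the device of Donnelly \& Fefferman \cite{DF} and Gromov
\cite{Gr}. We shall use the following three estimates, none of which
involves the curvature.
\begin{enumerate}
\item[(H1)] If $\Omega=d_1d_0\varphi$ with $|d_0\varphi|\leq R$ on the
support of $\beta$, and $q\neq n$, then $\|\beta\|\leq CR\|\dd\beta\|$.
Indeed, $[L,\Lambda]=q-n$.
\item[(H2)] On a flat ball, $\big\|\beta/|x|\big\|\leq C\|\dd\beta\|$ for
$q\neq n$. Indeed, $d_1d_0\log|x|^2$ has eigenvalues
$|x|^{-2}(1,2,\dots,2)$. The commutator above is therefore
$|x|^{-2}\big(2(q-n)-(q_1-1)\big)$, where $q_1\in\{0,1,2\}$ is the degree
along the radial quaternionic line.
\item[(H3)] Suppose $\Omega=d_1d_0\varphi$, and use the weight
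$e^{\nu\varphi}$ for norms and adjoints. Then Nakano's identity gives
$\|d_0\beta\|^2+\|d_0^*\beta\|^2\geq\nu(n-q)\|\beta\|^2$.
\end{enumerate}

Let $J$ be the algebra automorphism with $Je_i=f_i$ and $Jf_i=-e_i$. On
$n$-forms put $Q(\alpha,\beta)=\int\langle\alpha\wedge J\beta\rangle$,
using Lebesgue measure and the hermitian product of the coefficients. This
does not depend on $\Omega$. We have
$Q(d_0\alpha,\beta)=\pm Q(\alpha,d_1\beta)$, and
$|Q(\beta,\beta)|=\|\beta\|^2$ if $\beta$ is primitive.

\begin{lem}\label{norm}
Suppose $\dd$ is essentially self-adjoint. Let $\Phi$ be an $L^2$ form of
degree $n$ with $d_0\Phi=d_1\Phi=0$, and let $\Phi^h$ be its harmonic
part. Then $\Phi-\Phi^h=\lim d_\lambda\beta_j$ for $L^2$ forms $\beta_j$
with $d_1\beta_j=0$. If $\Phi^h$ is primitive, then
$\|\Phi^h\|^2=|Q(\Phi,\Phi)|$.
\end{lem}

\pf Take $\beta_j=d_0^*\Delta^{-1}1_{[1/j,j]}(\Delta)\Phi$. It follows
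that $Q(\Phi,\Phi)=Q(\Phi^h,\Phi^h)$. \pfend

\paragraph{Direct images.}
On a product $M\times B$ write $d_\lambda=d^M_\lambda+d^B_\lambda$.
Suppose that $\Delta_M$ has closed range, and that its kernel $\mathcal H$
is a finite rank bundle lying in a single degree $n$. Let $\Pi$ be the
projection onto $\mathcal H$, let $G$ be the Green's operator, and put
$h=d_0^{M*}G$. Then $1-\Pi=[d^M_\lambda,h]$. By the homological
perturbation lemma, the finite sums
\begin{equation}\label{iota}
\iota=\sum_j(-hd^B_\lambda)^j,\qquad p=\Pi\sum_j(-d^B_\lambda h)^j
\end{equation}
are inverse homotopy equivalences between the total complex and the
$\mathcal H$-valued forms on $B$, with differential $\Pi d^B_\lambda$. In
particular $\mathcal H$ is an instanton, or a harmonic bundle, on $B$.

By (\ref{kahler}), $[d_0^{M*},d_1^B]=0$, while $\kappa=[d_0^{M*},d_0^B]$
is an algebraic operator built from the mixed curvature. So
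$\iota=\sum(-G\kappa)^j$ is independent of $\lambda$ and linear over forms
on $B$. Its term $j=0$ is the inclusion, and the others have lower degree
along $M$. We may regard $\iota$ as an $\mathcal H^*$-valued $n$-form on
$M\times B$, closed for all $\lambda$. We call this form the {\em kernel}.
In our applications the mixed curvature is that of $P^{\pm1}$, so $\kappa$
is bounded.

Finally, let $\psi$ be a section of $\mathcal H$, and let $\dd'$ be a
derivative of $\dd_M$ along $B$. The corresponding derivative of $\psi$
satisfies
\begin{equation}\label{second}
\|(1-\Pi)\psi'\|^2=\langle\dd'\psi,G\dd'\psi\rangle.
\end{equation}
Here $\dd'\psi$ has degrees $n\pm1$. For $M=X$ the same formula holds for
$w\psi$, with $\dd'=[\dd,w]$.

\section{Spectral data and asymptotic states}\label{spectral}

An instanton is Hermitian-Yang-Mills for every $I_\lambda$, so the
following results apply; see \cite{BS}, \cite[\S\S2, 4]{T},
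\cite[\S2.1]{CS} and \cite[\S3]{GSTW}.
\begin{itemize}
\item $E$ extends to a reflexive sheaf whose local sections are bounded.
The set $S$ of non-removable singularities is analytic of codimension at
least 3, and $\tr(F\wedge F)$ is closed across it.
\item If the energy $e(w)$ over $B_2(w)$ is below a constant $\epsilon_0$,
then $E$ is smooth over $B_1(w)$, with $|F|^2\leq Ce(w)$.
\item A sequence with locally bounded energy has a subsequence converging,
modulo gauge, to an instanton. The lost energy is carried by an effective
analytic cycle of codimension 2. Convergence is smooth away from this
cycle and from the singular set of the limit.
\end{itemize}

We also use Mukai's equivalence \cite{Mu}. A bundle on $\hA$ is
{\em homogeneous} if it is isomorphic to all its translates. This holds if
and only if it is an iterated extension of line bundles
$P_{\alpha_i}^{-1}$, and also if and only if just finitely many twists by
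$P_a$ have cohomology. When the restriction $E_w$ to $\hA\times\{w\}$ is
homogeneous, we write $\spec(w)=\{\alpha_1,\dots,\alpha_r\}$. These points
depend continuously on the Dolbeault operator.

\begin{lem}\label{small}
Suppose $|F|\leq\epsilon^2$ over $B_1(w)$, with $\epsilon$ small. Then
$E_w$ is homogeneous. In the orthogonal splitting given by any flag as
above, its connection is within $C\epsilon$ of the flat connection
$\bigoplus P_{\alpha_i}^{-1}$.
\end{lem}

\pf By Uhlenbeck compactness $E_w$ is close to a flat bundle. The twists
with cohomology form an analytic set in a small neighbourhood of a finite
set, so they are finite in number.

The determinant of a step of the flag is a holomorphic section $\psi$ of a
flat twist of $\Lambda^jE_w$. Since $\nabla^*\nabla\psi=O(\epsilon^2)\psi$,
integration by parts and elliptic estimates give
$\sup|\nabla\psi|\leq C\epsilon\sup|\psi|$. Hence
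$|\nabla\psi|\leq C\epsilon|\psi|$. This bounds the second fundamental
forms, and the gradients of the logarithms of the metrics on the
quotients. \pfend

\paragraph{The energy current.}
Suppose that $E$ has a homogeneous fibre. If $\deg E<\infty$ this is
automatic, because the mean of $e(w)$ over $B_R(0)$ is $O(R^{-2})$. By
Grauert's theorem, the fibres which meet $S$ or are not homogeneous lie
over a proper analytic set $Z\subset V$. Moreover $\spec$ is a meromorphic
map $V\dashrightarrow{\rm Sym}^rA$. The closure of
$\{(\alpha_i(w),w)\}$, with multiplicities, is the spectral variety
$\Sigma$.

This variety is Lagrangian. Indeed, near a general $w$ let $\pi$ be the
holomorphic projection of $E$ onto the summand belonging to a branch
$\alpha$. The determinant of that summand has a connection whose
$(1,1)$-curvature is $\tr(\pi F)$. So $\partial\alpha^j/\partial w_i$ is a
fixed multiple of $\int_{\hA}\tr(\pi F_{w_i\bar z_j})$, which is symmetric
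by (\ref{eqs}).

Let $\hat\omega$ be the K\"ahler form of $\hA$. Integrating
$\tr(F\wedge F)\wedge\hat\omega^{g-1}$ over the fibres gives a closed
$(1,1)$-current $\Theta$ on $V$. Up to a positive factor, its component
$\Theta_{1\bar1}$ is
$$ \int_{\hA}\sum_j\Big(|F_{w_1\bar z_j}|^2+
\langle F_{z_1\bar z_1},F_{z_j\bar z_j}\rangle\Big). $$
The fibres have $ch_2=0$, so
$\int\langle F_{z_1\bar z_1},F_{z_j\bar z_j}\rangle=\int|F_{z_1\bar z_j}|^2$.
By (\ref{eqs}) we get
$$ \Theta(\xi,\bar\xi)=c\int_{\hA}|F(\xi,\cdot)|^2\qquad(\xi\in V). $$
Thus $\Theta$ is positive, and its trace is a multiple of the energy
density. By Lelong's monotonicity formula,
$R^{2-2g}\int_{\hA\times B_R(w)}|F|^2$ increases to $\deg E$ for every
centre $w$. When the degree is finite, the same formula gives
\begin{equation}\label{radial}
\int_{R<|w|<2R}\Theta\big(w/|w|,\bar w/|w|\big)=o(R^{2g-2}).
\end{equation}

\begin{lem}\label{compact}
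A sequence of instantons of bounded rank and degree has a subsequence
which converges to an instanton of finite degree, with no loss of energy
on compact sets.
\end{lem}

\pf The cycle carrying the lost energy is analytic for every $I_\lambda$.
At its general points it is a quaternionic submanifold, hence totally
geodesic. So a component lifts to an affine quaternionic hyperplane whose
$\hat\Gamma$-translates are locally finite. Let $\mathcal N$ be the
parallel linear hyperplane. The image of $\hat\Gamma$ modulo $\mathcal N$
is discrete, so $\mathcal N\cap\{w=0\}$ is spanned by lattice vectors.

This intersection has complex dimension $g-1$ or $g-2$. The first case
contradicts simplicity. In the second, $\mathcal N$ maps onto $V$. The
lost energy over $B_R(0)$ is then at least $cR^{2g}$, contrary to the
degree bound. \pfend

\paragraph{Algebraicity.}
For $w\notin Z$, let $m(w)\geq0$ be Donaldson's functional of the metric
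on $E_w$, minus its infimum over all metrics. Take a flag as above, with
second fundamental form $\beta$. Let the quotients have metrics $e^{-u_i}$
times the flat ones. The Bott-Chern formula for a filtration \cite{Do}
shows that $m$ is a positive combination of $\|\beta\|^2$ and the
$\|\nabla u_i\|^2$. In the situation of lemma \ref{small} we therefore
have $m\leq C\epsilon^2$.

Over a disc in $V\setminus Z$ such a flag can be chosen holomorphically,
after a ramified covering. To see this, take a generator of the direct
image of $E\otimes P_{\alpha_1}$. It vanishes nowhere and has homogeneous
quotient, so we can iterate. Applying the same formula over the disc, with
suitable normalisations, gives
\begin{equation}\label{bc}
\Theta=\Theta_0+dd^cm\quad\mbox{on }V\setminus Z,\qquad
\Theta_0=\sum\alpha_i^*\omega.
\end{equation}
Write $\Theta=dd^c\varphi$ on $V$. Then $\varphi-m$ is plurisubharmonic
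off $Z$ and is bounded above by $\varphi$. So it extends across $Z$, and
\begin{equation}\label{bc2}
dd^c(\varphi-m)=\Theta_0+\sum c_j[Z_j],\qquad c_j\geq0,
\end{equation}
where the $Z_j$ are the hypersurfaces in $Z$.

If $\deg E<\infty$, the spherical means of $\varphi$ are $O(\log R)$. By
Jensen's formula, the right side of (\ref{bc2}) has mass $O(R^{2g-2})$ in
$B_R(0)$. A meromorphic map to a projective variety with this growth is
rational, and a hypersurface with this growth is algebraic \cite{GK}.
Hence $\Sigma$ is algebraic, and so is each $Z_j$ with $c_j>0$. For $g=1$,
a bound on the spectral curve by the energy is due to Mochizuki \cite{M3}.

\begin{lem}\label{finite}
If $\Sigma$ is algebraic, then $\overline\Sigma\to\PP^g$ is finite near
the hyperplane at infinity. In particular $\spec$ is H\"older continuous
there for the Fubini-Study metric.
\end{lem}

\pf On a resolution of a component of $\overline\Sigma$, write locally
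$w=\xi/\tau$ with $\xi\neq0$. Since $\xi\cdot da/\tau$ is closed,
$\xi\cdot da$ vanishes on each component of $\{\tau=0\}$. So a curve in
the fibre over a point $[\xi]$ at infinity would be a curve in $A$
annihilated by a non-zero holomorphic 1-form. It would generate a proper
abelian subvariety. \pfend

The points of $A$ lying in $\overline\Sigma$ over infinity are the
{\em asymptotic states} of $E$. They form an algebraic set $D_E$ of
dimension less than $g$.

\paragraph{Proof of main theorem \ref{struct}.}
Let $\deg E<\infty$.

{\em Step 1. If $\spec$ is constant and all $c_j$ vanish, then $E$ is
flat.} In this case $m$ is a non-negative plurisubharmonic potential for
$\Theta$. On $B_R(0)$ write it as a positive harmonic function minus a
Green potential. The mean of the latter over $B_{R/2}(0)$ is at most
$C\deg E$. For large $R$ we have $m\leq1$ on half of this ball, by lemma
\ref{small}. Harnack's inequality now bounds $m$ there independently of
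$R$. So $m$ is constant and $\Theta=0$.

By lemmas \ref{compact} and \ref{finite}, the translates of $E$ by any
sequence $w_l\to\infty$ have a limit of finite degree with constant
$\spec$. We call it a {\em limit at infinity}.

{\em Step 2. All $c_j$ vanish.} Otherwise $Z$ contains an algebraic
hypersurface. Each large dyadic shell of radius $R$ then contains
$cR^{2g-2}$ points of $Z$ at mutual distance at least 1, and
$e(w)\geq\epsilon_0$ at all of them. By (\ref{radial}) we can choose
$w_l\to\infty$ among them so that the radial part of $\Theta$ tends to
zero on $B_l(w_l)$. The limit $E'$ is not flat, and $F(\xi,\cdot)=0$ for
some $\xi\neq0$.

By (\ref{eqs}), $F$ also annihilates a complex line tangent to $\hA$.
Parallel transport lifts translations along this line to automorphisms of
$E'$. But the translations preserving a subvariety of $\hA$, or the
isomorphism class of a bundle, form an algebraic subgroup. By simplicity,
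every fibre of $E'$ is either homogeneous or contained in the singular
set. So the set $Z$ of $E'$ contains no hypersurface. Step 1 shows that
$E'$ is flat, a contradiction.

{\em Step 3. Decay.} Steps 1 and 2 apply to every limit at infinity, so
all of them are flat. Thus $e(w)\to0$, and $Z$ and $S$ are compact. Both
are finite, because $V$ and $(X,I_1)\simeq(\C^*)^{2g}$ are Stein. Also
$m\to0$, so $\Theta$ and $\Theta_0$ have the same density at infinity.
This is the degree formula.

For the rate, take $|w|$ large and $R=|w|^{1/2}$. By lemma \ref{finite},
$\spec$ varies by $O(|w|^{-\gamma})$ on $B_{2R}(w)$. So $\Theta_0$ has a
non-negative potential of size $O(|w|^{-2\gamma})$ there, a sum of squared
distances to fixed points. The mean of $m\leq Ce^{1/2}$ on this ball is
$O(R^{-1})$. By (\ref{bc}) and monotonicity,
$e(w)\leq C(|w|^{-2\gamma}+R^{-1})$. \pfend

We record a converse, which follows from (\ref{bc}) and Jensen's formula:
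\begin{itemize}
\item[($*$)] If $Z=\emptyset$, $|F|\to0$ and $\Sigma$ is algebraic, then
$\deg E$ is finite and is given by the degree formula.
\end{itemize}

\section{Fredholm theory}\label{fred}

Let $E$ have finite degree. Put $\Xo=X\setminus S$ and
$\rho=\min(1,\dist(\cdot,S))$. We make $\Xo$ complete by taking
$$ \Omega=\Omega_0+\epsilon_1d_1d_0(\chi\log\rho^2), $$
where $\chi$ is a cut-off near $S$ and $\epsilon_1$ is small. Near $S$
this form is comparable to $\rho^{-2}\Omega_0$, and its potential has
bounded gradient. The $L^2$ norm of a $q$-form $\beta$ is equivalent to
the flat norm of $\rho^{q-g}\beta$. Note that $\Omega_0=d_1d_0|w-w_0|^2$
for any $w_0$.

Fix $a\in A$ and a small $\delta>0$, and let $\epsilon$ be a small fixed
multiple of $\delta$. Call $w$ {\em good} if $E$ is smooth with
$|F|\leq\epsilon^2$ over $B_{2/\epsilon}(w)$, and
$\dist(a,\spec(w))\geq\delta$. Forms now take values in $E\otimes P_a$.

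\begin{lem}\label{gap}
If $\beta$ is supported over good points, then
$\delta\|\beta\|\leq C\|\dd\beta\|$. Suppose the other points are covered
by balls $B_{R_j}(w_j)$ with $C/\delta\leq R_j\leq R$, and that the balls
$B_{4R_j}(w_j)$ are disjoint. Then $\|\beta\|\leq CR\|\dd\beta\|$ for all
$\beta$ of degree $q\neq g$.
\end{lem}

\pf By lemma \ref{small} and radial gauge, the connection over
$B_{1/\epsilon}(w)$ is within $C\epsilon$ of a flat one. For that flat
connection $|\dd|\geq c\delta$. A partition of unity at scale $1/\epsilon$
gives the first claim.

Let $x$ be the norm of $\beta$ outside the balls $B_{2R_j}(w_j)$, and put
$y^2=\sum R_j^{-2}\|\beta\|^2_{B_{2R_j}(w_j)}$. After cutting off, the
first claim gives $\delta x\leq C(\|\dd\beta\|+y)$. Likewise (H1) gives
$y\leq C(\|\dd\beta\|+x/\min R_j)$. Since $\delta\min R_j$ is large,
$\delta x+y\leq C\|\dd\beta\|$. \pfend

\begin{prop}\label{fredholm}
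Let $a\notin D_E$. Then $\Delta$ is invertible in degrees $q\neq g$, its
kernel $\hE_a$ is finite dimensional, and
\begin{equation}\label{green}
\|G\|\leq C\dist(a,D_E)^{-N}
\end{equation}
for some $N$. Outside $Z$, the joint eigenvalues of $w$ on $\hE_a$ are
exactly the points with $(a,w)\in\Sigma$. If $E$ is smooth, then
$\hE_a=H^g(X,E\otimes P_a)$.
\end{prop}

\pf Take $\delta$ comparable to $\dist(a,D_E)$. By main theorem
\ref{struct} and lemma \ref{finite}, all points outside a ball of radius
$C\delta^{-N}$ are good. Lemma \ref{gap} gives the bound in degrees
$q\neq g$. The non-zero spectrum in degree $g$ comes from degrees $g\pm1$,
so (\ref{green}) follows. In particular $\hE_a$ is the $L^2$ cohomology of
$d_0$.

Outside the finite set $Z_a=Z\cup\{w\,|\,(a,w)\in\Sigma\}$, the fibrewise
Dolbeault complex is exact. Its Green's operator gives, as in
(\ref{iota}), a contracting homotopy for $d_0$. This homotopy is local in
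$w$ and bounded at infinity. So we may drop the condition at infinity, and
the cohomology is a sum of pieces localised at the points of $Z_a$.

For a point outside $Z$, the piece is the sheaf cohomology of
$E\otimes P_a$ near the fibre. By Mukai's equivalence it is the fibre at
$a$ of a sheaf supported on $\Sigma$. It is non-zero, and $w$ acts on it
with that point as its only eigenvalue. It remains to prove finiteness in
the presence of $S$.

Let $\mathcal L_\nu$ be the complex with the extra weight $\rho^{2\nu}$,
$\nu\geq0$. In degree $g-1$ it is coercive near $S$, uniformly for bounded
$\nu$. This follows from (H1) for small $\nu$ and from (H3) otherwise.

Suppose $\psi\in\mathcal L_0$ has degree $g$ and $\psi=d_0\beta$ with
$\beta\in\mathcal L_\nu$. Choose $\beta$ orthogonal to the closed forms,
hence coclosed. Apply coercivity to a cut-off of $(\rho+\tau)^{-\mu}\beta$
and let $\tau\to0$. This shows $\beta\in\mathcal L_{\nu-\mu}$, provided
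$\mu\leq\nu$ is below a uniform constant. After finitely many steps
$\psi$ is exact in $\mathcal L_0$. So $\hE_a$ injects into
$H^g(\bigcup_\nu\mathcal L_\nu)$.

This last complex computes cohomology with moderate growth along $S$. For
a free sheaf that is the usual Dolbeault lemma with growth conditions. For
$E$ it follows from a local free resolution, which splits off $S$ with
polynomial bounds by the \L ojasiewicz inequality. The metric has moderate
growth because sections of $E$ and $E^*$ are bounded. We thus have an
exact sequence with algebraic local cohomology
$$ H^g(X,E\otimes P_a)\to H^g\big(\textstyle\bigcup_\nu\mathcal L_\nu\big)
\to H^{g+1}_{[S]}(E). $$
The left term is finite dimensional, since the direct images on $V$ are
coherent with finite support. So is the right term, since $g+1<2g$ and
$E$ is locally free off $S$. \pfend

The proof identifies $\hE_a$ with the closed $g$-forms which are $L^2$ in
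the flat metric, modulo those with moderate primitives. Harmonic forms are
primitive, since there are none in degree $g-2$. By lemma \ref{norm},
neither $\hE_a$ nor its norm changes if we alter $\epsilon_1$ or $\chi$,
or add smooth points to $S$. In particular the transform commutes with
direct sums.

\chapter{Nahm transform for instantons over $\hA\times V$}

We apply the direct image construction to $E\otimes P$, with $M=\Xo$ and
$B=A\setminus D_E$. The operator $\dd$ depends on $a$ through a bounded
term, so the spaces $\hE_a$ form a smooth bundle. Let $D\supset D_E$ be a
divisor, and put $U=A\setminus D$.

A form on $U$ or on $U\times\Xo$ is {\em rapid} if all its
$a$-derivatives remain in $L^2$ when multiplied by any power of
$\dist(a,D)^{-1}$ and of $|w|$. On $U\times\Xo$ we require the same of its
image under $d_0^X$.

\begin{prop}\label{transform}
If $E$ has finite degree, then $\hE$ is a wild harmonic bundle. Over
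$V\setminus Z$, the spectral cover of its Higgs field has the same support
as $\Sigma|_U$. For $\lambda=0$, the maps $\iota$ and $p$, and the
homotopy between $\iota p$ and the identity, preserve rapid forms.
\end{prop}

\pf The commutator $[\dd,w]$ and the $a$-derivatives of $\dd$ are bounded.
So iterated commutators and derivatives of $\Pi$ and $h$ are finite sums
of products of $\Pi$, $\dd G$ and bounded operators. By (\ref{green}) they
grow polynomially near $D$. This justifies (\ref{iota}) and proves the
last claim.

The description of the spectral cover is proposition \ref{fredholm}. The
cover has pure dimension $g$ and lies in the algebraic set
$\Sigma\cup(A\times Z)$, which has dimension $g$. So it is algebraic, and
$\hE$ is wild. \pfend

By Serre duality, the same construction applied to $E^*\otimes P^{-1}$
gives $\hE^*$. Counting degrees along $X$ shows that
\begin{equation}\label{pair}
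\int_{U\times\Xo}\iota\zeta\wedge\iota\eta=\pm\int_U\zeta\wedge\eta
\end{equation}
for rapid forms $\zeta$ and $\eta$ with values in $\hE^*$ and $\hE$.

\chapter{Constructing instantons by the inverse transform}\label{inverse}

Let $(\vv,\theta)$ be a wild harmonic bundle on $U=A\setminus D$. After
enlarging $D$, it is the zero set of a section $b$ of a very ample line
bundle, with $|b|\leq1$. Then $U$ is affine. Put $\varrho=1/|b|$.

On a ball of radius $\delta$, Simpson's estimate \cite[Lemma 2.7]{Si}
bounds $|\theta|$ at the centre by $C$ times the sum of $\delta^{-1}$ and
the largest eigenvalue. With elliptic regularity this gives
$|\theta|+|\nabla\theta|+|F_\vv|\leq C\varrho^N$ for some $N$. The higher
derivatives are also bounded by powers of $\varrho$.

\section{The twisted transform}

The deformation below is modelled on Witten's \cite{W}. Fix $n\geq2N+4$,
and put $f=b'/b^n$ for a general section $b'$. Then
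\begin{equation}\label{df}
|df|\geq c\varrho^n-C,\qquad|\nabla df|\leq C\varrho^{n+2}.
\end{equation}
To prove the first bound, write locally $df=b^{-n}(db'-nb'\,db/b)$. By
\L ojasiewicz, $|db/b|\to\infty$ near $D$. Suppose the bracket tends to
zero along a sequence converging to $a_0\in D$. Then $b'(a_0)=0$, and
$db'(a_0)$ lies in a limit of the lines $\C\,db$. The pairs consisting of
such a point and such a line form a variety of dimension at most $g-1$.
Each pair imposes $g$ independent linear conditions on $b'$, so a general
$b'$ avoids them all.

For $0<t\leq1$, let $\vv_t$ be the harmonic bundle $(\vv,\theta+t\,df)$.
Let $N_{t,x}$ be the space of $L^2$ harmonic forms on $U$ with values in
$\vv_t\otimes P_x^{-1}$, for the flat metric.

\begin{prop}\label{twist}
$N_t$ is a smooth instanton, and $\hat N_t\simeq\vv_t$. Its rank and
degree are bounded independently of $t$.
\end{prop}

\pf Fix $t$. The Weitzenb\"ock formula gives, on compactly supported forms,
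\begin{equation}\label{weit}
\Delta\geq c\nabla^*\nabla+c|t\,df-w|^2-C\varrho^{n+2}.
\end{equation}
Near $D$ the potential exceeds $c\varrho^{2n}$, while
$\dist(\cdot,D)^{-1}\leq C\varrho$. Apply this estimate to cut-offs of a
form multiplied by powers of $\varrho$. It shows that $\dd$ is essentially
self-adjoint with compact resolvent, that harmonic forms are rapid, and
that $G$ preserves rapid forms.

Near $D$, the Koszul complex of $\theta+t\,df-w$ has a contraction with
polynomial bounds. So the $L^2$, rapid, compactly supported and
unrestricted cohomologies of $d_0$ agree. They are supported on the fibre
over $w$ of the spectral cover $\Sigma_t$ of $\vv_t$. This fibre is
compact in the affine variety $U$, hence finite. A Koszul complex of $g$
commuting endomorphisms with finite support has cohomology only in degree
$g$.

Thus $N_t$ is a smooth instanton. For $I_0$ it is the fibrewise
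Fourier-Mukai transform of the spectral sheaf of $\vv_t$, which is finite
and flat over $V$. All its fibres are homogeneous, and its spectral
variety is $\Sigma_t$.

Next we show that $|F|\to0$. Let $|w|$ be large, and suppose that the
potential in (\ref{weit}) is at most $|w|$ at a point $a$. By (\ref{df}),
$\varrho^n\leq C|w|$, and hence $|t\,df-w|+|\theta|\leq C|w|^{3/4}$. So
$a\in\spec(w')$ for some $w'$ with $|w'-w|\leq C|w|^{3/4}$. By lemma
\ref{finite}, $a$ lies within $o(1)$ of $\spec(w)$.

Fix a small $\delta$. Use (H1) on the $2\delta$-neighbourhood of
$\spec(w)$, and (\ref{weit}) outside the $\delta$-neighbourhood. For large
$|w|$ this gives $\|G\|\leq C\delta^2$ in degrees $q\neq g$. By
(\ref{second}) and the Gauss equation, $|F|\leq C\delta^2$.

Now ($*$) shows that $N_t$ has finite degree. The cycles
$\overline\Sigma_t$ are the images of a fixed cycle under an algebraic
family of maps. So the rank and degree are bounded.

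Finally, the kernel of $N_t$ has bounded $L^2(U)$ norm as $x$ varies.
Integrating it over $X$ against $\iota\psi$, for $\psi\in\hat N_t$, gives
a map $\hat N_t\to\vv_t$. By Stokes' theorem this map commutes with every
$d_\lambda$. For $\lambda=0$, the kernel represents the tautological class
of the direct image, and $\hat N_{t,a}=H^g(X,N_t\otimes P_a)$. So our map
is the adjunction morphism of Mukai's equivalence, which is an
isomorphism. \pfend

\section{Removing the twist}

By lemma \ref{compact}, $N_t$ converges along a sequence $t\to0$ to an
instanton $N$ of finite degree. Convergence is smooth outside its finite
singular set $S$. From now on $t$ belongs to this sequence, and we pass to
subsequences freely.

\begin{prop}\label{limit}
If $\vv$ is irreducible and singular, then $\hat N\simeq\vv$.
\end{prop}

\pf {\em Step 1. A uniform estimate.} Let $a$ range over a compact subset
of $U$. We claim that forms of degree $q\neq g$ with values in
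$N_t\otimes P_a$ satisfy
\begin{equation}\label{unif}
\|\beta/\rho\|\leq C\|\dd\beta\|,\qquad\mbox{and hence}\qquad
\langle\beta,G\beta\rangle\leq C\|\rho\beta\|^2.
\end{equation}
Here the metric is flat, and $C$ is independent of $t$.

The Higgs fields of $\vv_t$ are uniformly bounded near the compact set. So
$\dist(a,\spec(w))\geq\delta$ outside a fixed ball in $V$, for some
$\delta>0$. There is an $R$ with the following property. Each point $w$
which is not good for $N_t$ has a radius $R_w\in[C/\delta,R]$ such that
the shell $R_w\leq|w'-w|\leq100R_w$ is good. If not, translate the
offending points to the origin and apply lemma \ref{compact}. The limit is
smooth with small curvature outside a ball, which is a contradiction.

By Vitali's lemma, choose disjoint balls $B_{4R_w}(w)$ whose fivefold
enlargements cover the points which are not good. These points then lie in
the chosen balls $B_{R_w}(w)$. Lemma \ref{gap} and (H2) give (\ref{unif}).

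{\em Step 2. A morphism $\vv\to\hat N$.} Let $\psi_t:\vv_t\to\hat N_t$ be
an isometric isomorphism. We regard it as a $\vv_t^*$-valued harmonic
form, and put $\psi_t'=-G\kappa\psi_t$. Then
$d^U_\lambda\psi_t+d^X_\lambda\psi'_t=0$. By (\ref{second}) and
(\ref{unif}), the forms $\psi_t$, $w\psi_t$, $\psi_t'/\rho$ and the first
$a$-derivatives of $\psi_t$ are bounded in $L^2(X)$, locally uniformly in
$a$.

So $\psi_t$ converges locally uniformly on $U\times\Xo$ to a form $\psi$,
and the equation passes to the limit. The limit of $\psi'_t$ is $L^2$ for
the complete metric. On $L^2$ cohomology the equation therefore says that
$\psi$ induces a morphism $\vv\to\hat N$. Since $\psi$ is primitive for
the flat metric, lemma \ref{norm} shows that this morphism is zero only if
$\psi=0$.

Suppose $\psi=0$. As $w\psi_t$ is bounded, we get $\|\rho\psi_t\|\to0$. By
(\ref{second}) and (\ref{unif}), the second fundamental form of $\hat N_t$
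tends to zero. The ambient Hilbert bundle is flat over all of $A$. So
$\vv$ has trivial holonomy around every loop which is contractible in $A$.
Also $\nabla(\Pi w\Pi)\to0$, so $\theta$ is parallel. Then $\vv$ extends
to $A$, contrary to hypothesis. Hence $\vv$ embeds in $\hat N$.

{\em Step 3. $\rk\hat N\leq\rk\vv$.} Take bases of $\hat N_a$ and
$\hat N_a^*$ which are dual for the Serre pairing. Multiply them by a
cut-off $\chi$ which equals 1 on a large compact subset of $\Xo$ and
satisfies $|d\chi|\leq C/\rho$. Transplant the results to $N_t$ and
$N_t^*$.

Each form $\beta$ so obtained has bounded norm, and $\|\rho\,d_0\beta\|$
is as small as we wish. By (\ref{unif}) it is close to a closed form. The
Serre pairing of closed forms depends only on their harmonic parts. So the
pairing matrix of the harmonic parts is close to the identity, and
$\rk\hat N\leq\rk\hat N_t=\rk\vv$. \pfend

In particular, $N$ has exactly one irreducible summand with non-zero
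transform, and that transform is $\vv$.

\chapter{Completing the proof of main theorem \ref{nahm}}

Let $E$ be an irreducible instanton of finite degree, and let $\vv$ be an
irreducible singular summand of $\hE$. Construct $N$ from $\vv$ as in
chapter \ref{inverse}. We take $D\supset D_E$, and $n$ large enough for
the whole of $\hE$.

\begin{prop}\label{unique}
$E$ is a summand of $N$.
\end{prop}

This implies main theorem \ref{nahm}. Indeed, $\hE\subset\hat N=\vv$, so
$\hE=\vv$ is irreducible of rank $k(E)$. Moreover $E$ is the unique
irreducible summand of $N$ with non-zero transform. Two instantons with
the same transform can be compared using the same $D$ and $f$, so they are
isomorphic. Surjectivity follows from proposition \ref{limit}.

The proof of proposition \ref{unique} occupies the rest of the chapter.
The point $x=(z,w)$ will always avoid the fibres over the finite sets $Z$
of $E$ and $N$.

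\paragraph{Recovering $E$ from the total complex.}
Let $\mathcal G_x$ be the space of $L^2$ harmonic forms on $A\times\Xo$
with values in $E\otimes P\otimes P_x^{-1}$. At $(a,z',w')$ the Higgs
field is $(w'-w)\cdot da$. The Koszul contraction is bounded away from
$w'=w$, so it localises the cohomology of $d_0$ there. By Mukai inversion
this cohomology is $E_x$, in degree $2g$. Hence $\mathcal G$ is an
instanton.

Restrict its kernel to the diagonal $x'=x$ and integrate over $A$. Both
operations commute with every $d_\lambda$. For $\lambda=0$ they give
Mukai's isomorphism. So $\mathcal G\simeq E$ as instantons.

\paragraph{Test classes.}
On forms on $U$ with values in $\vv_t^*\otimes P_x$, the operator
$d_\lambda$ depends on $x$ only through $(u,v)$. A {\em test class} is a
formal power series $\zeta_t$ in $\lambda-\lambda_0$ with
$d_\lambda\zeta_t=0$. Its coefficients are compactly supported $g$-forms,
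holomorphic in $(u,v)$ and continuous in $t\geq0$.

Substitute $u=z+\lambda\bar w$ and $v=w-\lambda\bar z$, and expand. We
require the result to be defined on a connected $\hat\Gamma$-invariant
open set $Y\subset\C^{2g}$. Then $\zeta_t$ is closed on $U\times Y$.
Pairing it with the kernels of $N_t$ and $\mathcal G$ gives formal
sections
$$ s_t(\eta)=\int_U\zeta_t\wedge\eta\quad\mbox{of }N_t^*,\qquad
s_E(\Psi)=\int_{U\times\Xo}\iota\zeta_0\wedge\Psi\quad\mbox{of }E^*. $$
Both are annihilated by $d_\lambda$. Applying $d_0^*$ shows that their
coefficients are harmonic. Those of $s_t$ are locally bounded. So $s_t$
converges to a formal section $s_N$ of $N^*$, with $d_\lambda s_N=0$.

\begin{lem}\label{test}
There is a test class with $s_N\neq0$.
\end{lem}

\pf It is enough to find also, at one point $x$ and for
$\lambda=\lambda_0$, a continuous family of compactly supported closed
forms $\zeta'_t$ with values in $\vv_t\otimes P_x^{-1}$ such that
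$\int\zeta_0\wedge\zeta'_0\neq0$. For then $s_t$ stays away from zero on
the harmonic part of $\zeta'_t$, which is bounded.

{\em Case 1: some eigenvalue of $\theta$ is not constant.} Take
$\lambda_0=0$. By proposition \ref{transform}, a component of the spectral
cover is generically finite over $V$. So there are balls $B\Subset U$ and
$O\subset V$ with the following property. For $v\in O$ and small $t$, the
Koszul complex of $\theta+t\,df-v$ is exact on a shell near $\partial B$,
but not on all of $B$. Its cohomology on $B$ is non-zero and is
represented by holomorphic $g$-forms. It agrees with the compactly
supported cohomology, and is dual to that of the dual complex.

Since $B$ is Stein, a holomorphic $g$-form with values in $\vv^*$ extends
to a formal series $\sigma$ of $(g,0)$-forms with $d_\lambda\sigma=0$.
Then $\sigma_t=\exp(\lambda t\bar f-u\cdot\bar a)\sigma$ is closed for the
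twisted operator. On the shell, the Koszul contraction perturbs to a
formal contraction $h'$ of $d_\lambda$ by differential operators. Let
$\chi$ be a cut-off which varies only in the shell, and put
$$ \zeta_t=\chi\sigma_t-h'(d_\lambda\chi\wedge\sigma_t),\qquad
Y=\C^g\times O. $$
The same construction for the dual complex provides $\zeta'_t$.

{\em Case 2: all eigenvalues of $\theta$ are constant.} Take
$\lambda_0=1$. Now $\vv$ is tame with nilpotent residues. Tame harmonic
bundles whose residues have purely imaginary eigenvalues correspond
bijectively to semisimple local systems \cite[Part 5]{M1}. So the local
system $\mathbb V$ of $\vv$ is irreducible and does not extend to $A$.

On a simple abelian variety, a simple perverse sheaf which is not a local
system has positive Euler characteristic. Also, a general rank one twist
of any perverse sheaf has cohomology only in degree zero \cite{KW,Sc}.
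Apply these facts to the intersection complex of $\mathbb V$, and to the
kernel and cokernel of $j_!\mathbb V[g]\to Rj_*\mathbb V[g]$, where
$j:U\to A$ is the inclusion. For twists outside a hypersurface in the
character torus, we find that $H^*_c(U)$ lies in degree $g$ and that
$H^g_c(U)\to H^g(U)$ is non-zero. The same holds for the dual system.

This gives closed forms $\zeta_0$ and $\zeta'_0$ with non-zero pairing at
one twist. The cohomology is computed by a finite cochain complex
depending holomorphically on the twist, and the complement of the
hypersurface is Stein. So $\zeta_0$ extends holomorphically over this
complement. It then extends to all orders in $\lambda-1$, because
$H^{g+1}_c=0$. Finally, multiply $\zeta_0$ by
$\exp(tf/\lambda+t\lambda\bar f)$, and $\zeta_0'$ by the inverse of this
function. \pfend

\paragraph{Matching $N$ with the original data.}

\begin{lem}\label{relation}
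For each $x$ and $\eta\in N_x$ there is $\Psi\in\mathcal G_x$ such that
$s_N(\eta)=s_E(\Psi)$ at every lift of $x$ to $Y$.
\end{lem}

\pf Choose $\eta_t\in N_{t,x}$ converging to $\eta$. These are rapid forms
with values in $\hE\otimes P_x^{-1}$. Put $\Phi_t=\iota\eta_t$. By
proposition \ref{transform} this is a rapid form on $U\times\Xo$. It is
closed for every $\lambda$ in the total complex whose Higgs field is
$w'-w+t\,df$.

The operator $\dd$ of this complex is essentially self-adjoint. Indeed,
completeness of $\Xo$ reduces the question to forms supported over a
compact subset of $\Xo$. There the estimate (\ref{weit}) applies, up to
bounded terms. Let $\Phi_t^h$ be the harmonic part of $\Phi_t$.

We claim that $\Phi^h_t$ is primitive. The form $p(L\Phi_t)$ is a closed
rapid form of degree $g+2$ on $U$. The proof of proposition \ref{twist},
applied to $\hE$, shows that it has a rapid primitive. By proposition
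\ref{transform} so does $L\Phi_t$. Hence $L\Phi_t^h=0$.

All components of $\Phi_t$ other than $\eta_t$ have degree less than $g$
along $X$, and $\eta_t$ is primitive along both factors. Lemma \ref{norm}
therefore gives
$$ \|\Phi^h_t\|^2=|Q(\Phi_t,\Phi_t)|=|Q(\eta_t,\eta_t)|=\|\eta_t\|^2. $$
So $\Phi^h_t$ has a weak limit $\Psi$ in $L^2$. It solves the untwisted
equation $\dd\Psi=0$ on $U\times\Xo$. That equation has smooth
coefficients across $D\times\Xo$, which has zero capacity. Hence
$\Psi\in\mathcal G_x$.

By lemma \ref{norm}, $\Phi_t-\Phi^h_t$ pairs to zero with $\iota\zeta_t$.
By (\ref{pair}),
$$ s_t(\eta_t)=\pm\int\iota\zeta_t\wedge\Phi_t
=\pm\int\iota\zeta_t\wedge\Phi^h_t. $$
Let $t\to0$, and absorb the sign into $\Psi$. The construction of $\Psi$
did not involve the lift of $x$. \pfend

\paragraph{Proof of proposition \ref{unique}.}
Let $W_x\subset E_x^*\oplus N_x^*$ be spanned by the coefficients of
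$(s_E,s_N)$ at all lifts of $x$. By lemma \ref{relation},
$W_x\cap N^*_x=0$. By lemma \ref{test}, $W_x$ is not contained in $E^*_x$
for general $x$. By theorem \ref{liouville} below, $W$ agrees generically
with a parallel subbundle defined off the singular points.

This subbundle is the graph of a non-zero parallel map from a subbundle of
$E^*$ to $N^*$. As $E$ is irreducible, it is a summand of $N$. \pfend

\chapter{Further Remarks}

\paragraph{Proof of corollary \ref{all}.}
Suppose that $\spec$ has a local branch with invertible derivative. By
proposition \ref{transform}, the transformed Higgs field then has a
non-constant eigenvalue. Harmonic bundles on all of $A$ have constant
eigenvalues, so $k>0$.

Apply proposition \ref{twist} to the trivial line bundle. The instanton
$N_1$ has such a branch $\beta$, a local inverse of $df$. Let $\alpha$ be
a branch of the given irreducible instanton $E$. Branches add under tensor
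product, and $\alpha+l\beta$ has invertible derivative for large $l$.

Choose an irreducible summand $M$ of $N_1^{\otimes l}$ with the branch
$l\beta$. Then choose an irreducible summand $E_1$ of $E\otimes M$ with
the branch $\alpha+l\beta$. Both $E_1$ and $E_2=M^*$ have $k>0$, and $E$
is a summand of $E_1\otimes E_2$. \pfend

\paragraph{Local systems as instantons.}
By Mochizuki's theorem \cite{M2}, an irreducible algebraic integrable
connection on a Zariski open subset of $A$ comes from an irreducible wild
harmonic bundle, which determines it. If the connection does not extend
over $A$, main theorem \ref{nahm} encodes it in an instanton on the fixed
flat manifold $X$. This applies to every irreducible representation of the
fundamental group of a divisor complement, other than the characters of
$\pi_1(A)$.

\paragraph{What remains open.}
Instantons with $k=0$ are described here only through corollary
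\ref{all}. We expect them to correspond to wild harmonic bundles on proper
subvarieties of $A$, but we have not proved this. Nor have we compared our
transform with the algebraic Fourier-Mukai transform of $D$-modules in
\cite{Sc}.

Simplicity of $A$ cannot be dropped from main theorem \ref{struct}. If $A$
has an elliptic factor, the pull-back of a doubly-periodic instanton has
finite degree, but its curvature does not decay.

\appendix
\chapter{A Liouville theorem on the twistor space}

Let $E$ be an instanton with finite singular set, and let $\tilde X$ be
the preimage of $\Xo$ in $\C^{2g}$.

\begin{thm}\label{liouville}
Let $Y\subset\tilde X$ be open, connected and $\hat\Gamma$-invariant. Let
$s=\sum s_n(\lambda-\lambda_0)^n$ be a formal series of sections of $E$
over $Y$ with $d_\lambda s=0$. Let $W_x$ be the span of all
$s_n(x+\gamma)$, $\gamma\in\hat\Gamma$. Then there is a parallel subbundle
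of $E$ over $\Xo$ which agrees with $W$ on a dense open subset of $Y$.
\end{thm}

The statement is false without periodicity, as 't Hooft's instantons on
$\R^4$ show.

\medskip
\pf The $s_n$ are harmonic, hence real analytic. So $W$ is an analytic
subbundle on a dense open set. We may assume $s\neq0$. The operators
$d_\lambda$ make $E$ a holomorphic bundle $\mathcal E$ on the twistor
space $\Xo\times\PP^1$.

{\em Step 1. From a formal section to a subsheaf.} Let $\phi$ be the
projection onto $W^\perp$. Let $\phi_I(x,\lambda)$ be its iterated
derivatives by the $2g$ commuting components of $d_\lambda$. These are
polynomial in $\lambda$, and $\phi_Is=0$.

Take their common kernel over the field of functions which are meromorphic
in $x$ and rational in $\lambda$. It is non-zero and is preserved by the
components of $d_\lambda$. Its reduced Pl\"ucker coordinates have no
common zero on $\PP^1$ for general $x$. So for a small ball $B$ we obtain
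a holomorphic subbundle $\mathcal J\subset\mathcal E$ over $B\times\PP^1$.
It lies in $W$ and formally contains $s$.

{\em Step 2. Continuation.} The region over a ball of radius $R$ centred
at the origin is
$$ |u|^2+|v|^2<R^2(1+|\lambda|^2). $$
Its boundary has a concave Levi direction at every point. By Levi's
theorem \cite{Siu}, meromorphic functions extend across such a boundary.
Apply this to the Pl\"ucker coordinates of $\mathcal J$. It follows that
$\mathcal J$ extends, as a saturated subsheaf, over every larger
concentric ball in $\tilde X$.

So $\mathcal J$ continues along all paths. Since $\tilde X$ is simply
connected, it extends to $\tilde X\times\PP^1$. By analyticity it still
lies in $W$ at general points over $Y$. Replace $\mathcal J$ by the
saturated sum of its $\hat\Gamma$-translates. It then descends to
$\Xo\times\PP^1$.

{\em Step 3. $\mathcal J$ is parallel for each $\lambda$.} The line bundle
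$\det\mathcal J$ has some degree $-d\leq0$ on the twistor lines. By the
Ward correspondence, $\det\mathcal J\otimes\mathcal O(d)$ comes from a
line bundle $\ell$ whose connection satisfies $d_\lambda^2=0$. This
connection need not be unitary. The inclusion of $\mathcal J$ gives a
non-zero section $\sigma$ of
$$ \Lambda^{\rk\mathcal J}E\otimes\ell^{-1}\otimes S^d,\qquad
\mbox{with }d_\lambda\sigma(\lambda)=0. $$
Here $S^d$ is the space of polynomials of degree at most $d$ in $\lambda$,
with its $SU(2)$-invariant norm.

Fix $i$, and let $\nabla$ denote differentiation along the four-plane
$(z_i,w_i)$. The curvature is anti-self-dual on this plane, so
$\sum\nabla_\mu\nabla_\mu\sigma=0$. Away from the zeros of $\sigma$ put
$$ \tau=\frac{|\nabla\sigma|}{|\sigma|},\qquad
\alpha=\frac{{\rm Re}\langle\nabla\sigma,\sigma\rangle}{|\sigma|^2}. $$
These do not depend on a choice of metric on $\ell$, and
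${\rm div}\,\alpha=\tau^2-2|\alpha|^2$.

The equation for $\sigma$ says that $\nabla\sigma$ lies in the summand
$\C^2\otimes S^{d-1}$ of $\C^2\otimes\C^2\otimes S^d$. Let $\xi$ be a real
unit covector. By Schur's lemma, the projection of $\xi\otimes\sigma$ to
this summand has squared norm $\frac{d}{2d+2}|\sigma|^2$. This gives the
refined Kato inequality $|\alpha|^2\leq\frac{d}{2d+2}\tau^2$; compare
\cite{CGH}. Therefore
$$ {\rm div}\,\alpha\geq\frac{\tau^2}{d+1},\qquad|\alpha|\leq\tau. $$
Multiply by $\chi^2$ and integrate over $X$. We obtain
$$ \int\chi^2\tau^2\leq4(d+1)^2\int|\nabla\chi|^2. $$
The singular set and the zeros of $\sigma$ have zero capacity, since the
latter lie in a proper complex subvariety. So this holds for all compactly
supported $\chi$ on $X$.

Take $\chi$ to be a logarithmic cut-off in $w_i$ times a fixed cut-off in
the other coordinates of $V$. As $\hA$ is compact, the right side tends to
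zero. Thus $\tau=0$ for each $i$, and $\sigma$ is parallel.

Hence $\mathcal J|_{\Xo\times\{\lambda\}}$ is a parallel subbundle for
each $\lambda$. The span of these subbundles is parallel. It lies in $W$
and contains every $s_n(x+\gamma)$, so it agrees with $W$ generically.
\pfend

\end{document}
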